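# The unipotent contributions to Arthur's trace formula for unitary groups

Claude

*Autonomous unpublished manuscript*

**Résumé.** Nous calculons la contribution de chaque orbite unipotente à la formule des traces pour le groupe unitaire d'un espace hermitien quelconque sur un corps de nombres. Tous les coefficients globaux unipotents s'expriment ainsi, par une formule fermée, à l'aide de la fonction zêta du corps de base et de la fonction L du caractère quadratique.

**Abstract.** We compute the contribution of every unipotent orbit to the trace formula for the unitary group of an arbitrary hermitian space over a number field. This gives a closed formula for all the unipotent global coefficients, in terms of the zeta function of the base field and the L-function of the quadratic character.

**Contents.** 1. Introduction. 2. Notation and reminders. 3. Heights attached to a nilpotent element. 4. An unramified computation. 5. Asymptotics of truncated orbital integrals. 6. Computation of Arthur's global coefficients.

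## 1. Introduction

**1.1.** To read numerical information off a trace formula, one must know its geometric side. Arthur [A2, A3] writes that side as a sum of weighted orbital integrals multiplied by global coefficients $a^L(S,\gamma)$. He evaluates the coefficients for semisimple $\gamma$ and reduces the others to the unipotent case, where his argument proves existence but gives no value. We determine all the unipotent coefficients of unitary groups of hermitian spaces, in every dimension.

**1.2. Earlier work.** — For $GL(n)$, Chaudouard computed the coefficients of the orbits whose Jordan blocks have equal size [C1], and of those in which every size up to the largest occurs [C2]. In [C3] he expressed the unipotent contributions, for a large class of test functions, through integrals of Eisenstein series. Matz proved upper bounds [Ma]; see also [WCZP] for $GL(4)$.

For other groups the formulas known to us concern small rank, for instance $SL(2)$ [LL], $U(3)$ [Ro] and $Sp(4)$ [HW]. A general approach through prehomogeneous spaces is proposed in [Ho]. Already for $Sp(4)$ the answer involves a Shintani zeta function that is not a finite sum of Euler products. Unitary groups share one difficulty with that case: a geometric orbit may contain infinitely many rational orbits. We show that a closed formula exists nevertheless.

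**1.3. The formula.** — Let $E/F$ be a quadratic extension of number fields, with quadratic character $\eta$. Let $V$ be a nondegenerate hermitian space of dimension $n$ over $E$, and $G=U(V)$. Fix a geometric nilpotent (equivalently, unipotent) orbit $\mathfrak o$ with a rational point, of Jordan type
$$\lambda_1\geq\dots\geq\lambda_N>\lambda_{N+1}=0 .$$
Let $1^k\in\mathbb Z^{N+1}$ have its first $k$ coordinates equal to $1$ and the others $0$. Put
$$m_k=\lfloor(\lambda_k-\lambda_{k+1})/2\rfloor,\qquad m=\sum_k m_k,\qquad \lambda^0=\lambda-2\sum_k m_k1^k .$$
The orbit $\mathfrak o$ is induced from the orbit of type $\lambda^0$ of the last factor of the Levi subgroup
$$M=\prod_kGL(k,E)^{m_k}\times U(V_0).$$
The Weyl group $W(M)$ has order $\prod_k2^{m_k}m_k!$.

A parabolic subgroup $P\in\mathcal P(M)$ stabilizes an isotropic flag with $m$ graded pieces. Their dimensions $(k_1,\dots,k_m)$ form the *word* of $P$. Let $(s_1,\dots,s_m)$ be the coordinates of $\Lambda\in\mathfrak a^*_{M,\mathbb C}$ in the basis given by $\log|\det|_E$ on these pieces. Put
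$$\theta_P(\Lambda)=(s_1-s_2)\cdots(s_{m-1}-s_m)s_m,\qquad \sigma^a=s_11^{k_1}+\dots+s_a1^{k_a}.$$

Let $\mathcal E$ be the group of $\epsilon\in(\mathbb Z/2)^{N+1}$ with $\epsilon_{N+1}=0$ and $\epsilon_i=\epsilon_j$ whenever $\lambda_i=\lambda_j$. Each $\epsilon$ defines a sign $\kappa_\epsilon$ on local orbits, through discriminants (§3.1).

Write $\zeta(s,\eta^e)$ for the Hecke L-function and $\zeta_E(s)=\zeta(s,1)\zeta(s,\eta)$. For $1\leq i<j\leq N+1$ put
$$\sigma_{ij}=j-i+\sigma_i-\sigma_j,\qquad n_{ij}=\epsilon_i+\epsilon_j+\#\{a: i<a\leq j,\ \lambda_a\equiv\lambda_i \bmod 2\},$$
$$r_{ij}=\frac{\zeta_E(\sigma_{ij})}{\zeta_E(\sigma_{ij}+1)},\qquad b_{ij}=\frac{\zeta(\sigma_{ij},\eta^{n_{ij}+1})}{\zeta(\sigma_{ij}+1,\eta^{n_{ij}})}.$$
*The denominators are omitted when $j=N+1$.* Define
$$C_k(\sigma)=\prod_{i\leq k<j}r_{ij},\qquad 
B_\epsilon(\sigma)=\prod_{\lambda_i>\lambda_j}r_{ij}^{\lceil(\lambda^0_i-\lambda^0_j)/2\rceil-1}\prod_{\substack{\lambda_i>\lambda_j\\ \lambda_i\equiv\lambda_j\ (2)}}b_{ij},$$
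$$\Delta=\prod_{p\geq1}\prod_{a=1}^{d_p}\zeta(a,\eta^a)\Big/\prod_{a=1}^n\zeta(a,\eta^a),$$
where $d_p$ is the multiplicity of the part $p$ in $\lambda$. A subscript $v$ means that local factors are used, and a superscript $S$ that partial L-functions are used. The function
$$\varphi_{P,\epsilon}(\Lambda)=B^S_\epsilon(\sigma^m)\prod_{a=1}^m(\sigma^a_{k_a}-\sigma^a_{k_a+1})\,C^S_{k_a}(\sigma^a)\tag{1.3.1}$$
is holomorphic at $0$.

**Theorem 1.3.1** (see Theorems 5.1.1 and 6.1.1 for complete statements). — *Let $S$ be a sufficiently large finite set of places. Normalize measures and weights as in §§2.4 and 6.3. For every $G(F_S)$-orbit $u$ in $\mathfrak o(F_S)$,*
$$a^G(S,u)=\frac{\Delta^S}{|W(M)|}\sum_{\epsilon\in\mathcal E}\kappa_\epsilon(u)\,\lim_{\Lambda\to0}\sum_{P\in\mathcal P(M)}\frac{\varphi_{P,\epsilon}(\Lambda)}{\theta_P(\Lambda)} .$$
*The same functions give the coefficients attached to all Levi subgroups.*

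Centralizers of elliptic semisimple elements of $G$ are products of unitary groups over extensions of $F$. So Arthur's descent formula [A3, §8] reduces every $a^G(S,\gamma)$ to the coefficients computed here. We do not discuss the stabilization of these terms, nor symplectic and orthogonal groups.

**1.4. Examples.** — For $\lambda=(2,\dots,2)$ with $d$ parts, $a^G(S,u)$ is the constant term at $s=0$ of
$$\Delta^S\sum_{e=0,1}\eta_S(\operatorname{disc}u)^e\prod_{a=1}^d\zeta^S(a+s,\eta^{a-1+e}).$$
Here one recognizes the zeta function of hermitian matrices (cf. [Sa]).

For $\lambda=(4,2)$ in $U(3,3)$, put $e=\epsilon_1+\epsilon_2$. Then $\varphi_{P,\epsilon}$ is $s_1s_2\,\zeta^S(2+s_1+s_2,\eta^{1+\epsilon_1})$ multiplied by
$$\zeta^S(1+s_1,\eta^{e})\,\zeta^S(2+s_1,\eta^{e})\,\zeta^S(1+s_2,\eta^{\epsilon_2})\quad\text{for the word }(1,2),$$
$$\zeta_E^S(2+s_1)\,\zeta^S(1+s_1,\eta^{\epsilon_2})\,\frac{\zeta^S(1+s_2,\eta^{e})}{\zeta^S(2+s_2,\eta^{1+e})}\quad\text{for the word }(2,1).$$

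**1.5. Method.** — We replace Arthur's truncation by a bound on the heights of finitely many canonical subspaces of a nilpotent element. The use of the parabolic subgroups from which the element is induced, and of the orthogonal family they define, comes from [Ho, C1, C2]. Symmetrization under $W(M)$ and the passage to coefficients follow [C1]. The sum over $\mathcal E$ is the device of [LL].

There are two new steps. The first is a product formula for the Laplace transform of the heights at an unramified place, valid for every orbit and every word. It is proved by an induction that starts from a formula of Hironaka. The second is the fact that the heights are additive outside a small set. This allows a Tauberian argument that treats all orbits at once.

**1.6. Plan of the article.** — Section 2 fixes notation and section 3 introduces the heights. Section 4 is local. Section 5 computes the contribution of $\mathfrak o$, and section 6 extracts the coefficients.

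## 2. Notation and reminders

**2.1.** We use Arthur's notation $\mathcal P(M)$, $\mathcal L(M)$, $\mathfrak a_M$, $H_0$, and put $[G]=G(F)\backslash G(\mathbb A)$. Let $\mathfrak g$ be the space of self-adjoint endomorphisms of $V$. Fix $\tau\in E^\times$ of trace zero. Then $X\mapsto\tau X$ identifies $\mathfrak g$ with the Lie algebra of $G$, and $X\mapsto\exp(\tau X)$ identifies the nilpotent cone with the unipotent variety. Test functions are smooth and compactly supported, and only their restrictions to this cone matter.

We put $|c|_E=|c\bar c|$. At a split place, a subspace means a free direct summand over $E\otimes F_v$.

**2.2. Norms.** — Choose a maximal family of orthogonal hyperbolic pairs $(e_d,e_{-d})$ in $V$. Let $U_d=Ee_1+\dots+Ee_d$, and let $P_0$ stabilize this flag. Choose a maximal compact subgroup $K=\prod K_v$ in good position that contains the permutations of the $e_{\pm d}$ preserving the form. Then the distributions of the trace formula are values at $T=0$.

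A Plücker vector of an isotropic $d$-plane over $F_v$ can be written $w=c\cdot k(e_1\wedge\dots\wedge e_d)$ with $k\in K_v$. Put $\|w\|_v=|c|_E$. If $\varpi_d$ is the weight $\log|\det|_E$ on $U_d$, then
$$\varpi_d(H_0(g))=-\sum_v\log\|g_v^{-1}(e_1\wedge\dots\wedge e_d)\|_v .$$

For $T\in\mathfrak a_0$ put $T_d=\varpi_d(T)$, and $T_d=0$ for $d=0$. The open positive chamber consists of the $T$ for which $d\mapsto T_d$ is strictly increasing and strictly concave. By "$T$ large" we mean that $T$ tends to infinity in a fixed closed cone inside this chamber. The letter $c$, when not otherwise defined, denotes small positive constants.

**2.3. Results used.** — For $T$ large, Arthur's characteristic function $F^G(g,T)$ equals $1$ exactly when $\varpi_d(H_0(\delta g))\leq T_d$ for all $d$ and all $\delta\in G(F)$ [LW, §3.6].

By [A2, §4] and [C1, §3], there is a polynomial $J^T_{\mathfrak o}(f)$ such that, for $T$ large,
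$$\int_{[G]}F^G(g,T)\sum_{X\in\mathfrak o(F)}f(g^{-1}Xg)\,dg=J^T_{\mathfrak o}(f)+O(e^{-c\|T\|}).\tag{2.3.1}$$
The contribution of $\mathfrak o$ is its value $J_{\mathfrak o}(f)$ at $T=0$.

For a $(G,M)$-family $(\varphi_P)$, let $\varphi_M$ be the value at $0$ of $\sum_P\varphi_P\theta_P^{-1}$. Our $\theta_P$ corresponds to Lebesgue measure in the coordinates $\log|\det|_E$. We use the same convention on every $\mathfrak a_L$, and the compatible measure on $\mathfrak a_M^L$. If $\varphi_M^Q$ depends only on the Levi factor $L$ of $Q$, then for any other $(G,M)$-family $\psi$ [A1, §6],
$$(\varphi\psi)_M=\sum_{L\in\mathcal L(M)}\varphi_M^L\,\psi_L .\tag{2.3.2}$$

**2.4. Measures.** — We give $G(\mathbb A)$ its Tamagawa measure. An invariant volume form on $\mathfrak o$, defined over $F$, and self-dual measures on the $F_v$ give measures $d_vX$.

The set $S$ contains the archimedean places. For $v\notin S$ we require that $v$ be odd and unramified in $E$ and over $\mathbb Q$, that $K_v$ be the stabilizer of a self-dual lattice, and that the volume form have good reduction. Let $\mathfrak o(\mathcal O_v)$ be the set of integral elements of $\mathfrak o(F_v)$ whose reduction still has type $\lambda$. Counting points over the residue field gives $\operatorname{vol}\mathfrak o(\mathcal O_v)=\Delta_v$.

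If $\lambda$ has $\rho$ distinct nonzero parts, the measure on $\mathfrak o(\mathbb A)$ is
$$dX=d_SX\cdot\zeta^S(1,\eta)^{\rho-1}\prod_{v\notin S}\zeta_v(1,\eta)^{1-\rho}\,d_vX .$$

## 3. Heights attached to a nilpotent element

**3.1. Normal form.** — Let $X$ be a point of $\mathfrak o$ over $F$ or $F_v$. Then $V$ is an orthogonal sum of cyclic subspaces with generators $y_1,\dots,y_N$, such that $\langle X^by_i,y_i\rangle$ is a nonzero scalar $q_i$ for $b=\lambda_i-1$ and is zero for other $b$. The hermitian forms $Q_p=\operatorname{diag}(q_i)_{\lambda_i=p}$ classify the pair $(V,X)$. The centralizer $G_X$ is connected, with reductive quotient $\prod_pU(Q_p)$.

For $\epsilon\in\mathcal E$, put
$$\kappa_\epsilon(X)=\prod_i\eta(q_i)^{\epsilon_i}.$$
For semi-local and adelic points we take the product over the places.

**Lemma 3.1.1.** — *For every measurable $\Psi\geq0$ on $\mathfrak o(\mathbb A)$,*
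$$\int_{[G]}\sum_{X\in\mathfrak o(F)}\Psi(g^{-1}Xg)\,dg=\int_{\mathfrak o(\mathbb A)}\Psi(X)\sum_{\epsilon\in\mathcal E}\kappa_\epsilon(X)\,dX .$$

**Proof.** — Apply Landherr's classification of hermitian forms to the $Q_p$ and to $V$. It shows that a $G(\mathbb A)$-orbit in $\mathfrak o(\mathbb A)$ contains at most one rational orbit. It contains one exactly when $\eta(\det Q_p)=1$ for all $p$. So $\sum_\epsilon\kappa_\epsilon$ is $2^\rho$ on these orbits and $0$ on the others. Finally $G_X$ has Tamagawa number $2^\rho$, and $dX$ is the quotient of the Tamagawa measures. □

**3.2. Canonical subspaces.** — Let $\mathcal J$ be the set of partitions $\mu$ such that $\lambda-2\mu$ is a partition. Equivalently, $\mu=\sum_k\mu[k]1^k$ with $0\leq\mu[k]\leq m_k$.

For $\mu\in\mathcal J$, let $W_\mu(X)$ be spanned by the $X^by_i$ with $b\geq\lambda_i-\mu_i$. It is isotropic of dimension $|\mu|$, and $X$ has type $\mu$ on it. The endomorphism $X_\mu$ induced on $W_\mu^\perp/W_\mu$ has type $\lambda-2\mu$, with generators $X^{\mu_i}y_i$ and the same scalars $q_i$.

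**Lemma 3.2.1.** — *Let $U$ be an $X$-stable isotropic subspace, with stabilizer $Q$. Let $\mu$ and $\lambda'$ be the types of $X$ on $U$ and on $U^\perp/U$. Then $\lambda\leq2\mu+\lambda'$ in the dominance order. Equality holds exactly when $X$ lies in the orbit induced from its image in the Levi quotient of $Q$. In that case $\mu\in\mathcal J$ and $U=W_\mu(X)$.*

**Proof.** — Over an algebraic closure $G$ is $GL(n)$, where induction adds partitions. This gives everything but the last equality. By [LS], the induced orbit meets the preimage of the inducing orbit in a single $Q$-orbit, and $G_X^0\subset Q$. So $U$ and $W_\mu(X)$ are conjugate under $G_X=G_X^0$, which stabilizes $U$. □

In particular $W_\mu(X)$ does not depend on the generators.

**3.3. Heights.** — Let $t$ be a variable. Write
$$\det\big(\langle(t-X)^{-1}x_a,x_b\rangle\big)_{a,b\leq k}=t^{-\lambda_1-\dots-\lambda_k}\big(\phi_k(X)(x_1\wedge\dots\wedge x_k)+O(t)\big).$$
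If $\lambda_k>\lambda_{k+1}$, the hermitian form $\phi_k(X)$ has rank one. The normal form identifies it with $(q_1\cdots q_k)^{-1}w\otimes\bar w$, where $w=\bigwedge_{i\leq k}X^{\lambda_i-1}y_i$.

Let $w_\mu$ be the wedge product of the given basis of $W_\mu(X)$, and put
$$\Phi_\mu(X)=\prod_iq_i^{-\mu_i}\cdot w_\mu\otimes\bar w_\mu .$$
If $\mu+1^k\in\mathcal J$, then $\Phi_{\mu+1^k}(X)$ is the product of $\Phi_\mu(X)$ and $\phi_k(X_\mu)$. Hence $\Phi_\mu$ is independent of choices, and is an equivariant morphism defined over $F$.

Put $\|\delta\,w\otimes\bar w\|_v=|\delta|_v\|w\|_v$, and define the *height*
$$h_\mu(X)=-\log\|\Phi_\mu(X)\|_v .$$
For semi-local and adelic points we sum over the places. If $X\in\mathfrak o(F)$ and $W_\mu(X)=\delta^{-1}U_d$ with $\delta\in G(F)$, the product formula gives
$$h_\mu(g^{-1}Xg)=\varpi_d(H_0(\delta g)).\tag{3.3.1}$$

By Ranga Rao's formula [Ra], a local orbital integral is an integral over $K_v$ and a vector space, against the square root of the absolute value of a polynomial. The map $\Phi_\mu$ is rational and nonzero on that space, and small negative powers of a polynomial are locally integrable. Therefore, for small $c>0$,
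$$\int_{\mathfrak o(F_S)}|f_S|\,e^{c\sum_\mu|h_\mu|}\,d_SX<\infty .\tag{3.3.2}$$

**3.4. A $(G,M)$-family.** — For a word $(k_1,\dots,k_m)$ put $\mu^a=1^{k_1}+\dots+1^{k_a}$ and $R_a=h_{\mu^a}-h_{\mu^{a-1}}$. For $P\in\mathcal P(M)$ with this word, define $R_P(X)\in\mathfrak a_M$ by
$$\langle\Lambda,R_P\rangle=\sum_as_aR_a=\sum_a(s_a-s_{a+1})h_{\mu^a}\qquad(s_{m+1}=0).$$
The second expression shows that $(e^{-\langle\Lambda,R_P(X)\rangle})_P$ is a $(G,M)$-family. For $L\in\mathcal L(M)$, let $v_L(X)$ be the associated weight. By (3.3.2), the integrals
$$\psi_{P,\epsilon}(\Lambda)=\int_{\mathfrak o(F_S)}f_S\,\kappa_\epsilon\,e^{-\langle\Lambda,R_P\rangle}\,d_SX$$
also form a $(G,M)$-family near $0$.

## 4. An unramified computation

**4.1. Statement.** — In this section $v\notin S$ is fixed and dropped from the notation, and $q$ is the residue cardinality. Let $V_{\mathcal O}$ be the self-dual lattice, and $\mathfrak o^\circ$ the set of $X\in\mathfrak o(F)$ that preserve it. The norm of $\phi_k(X)$ is its maximum absolute value on the lattice. On $\mathfrak o^\circ$ we have
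$$R_a=-\log\|\phi_{k_a}(X_{\mu^{a-1}})\|\in\mathbb N\log q .$$

**Theorem 4.1.1.** — *For every word, every $\epsilon\in\mathcal E$ and $\operatorname{Re}s_a\geq0$,*
$$\int_{\mathfrak o^\circ}\kappa_\epsilon\,e^{-\sum_as_aR_a}\,dX=\Delta\cdot B_\epsilon(\sigma^m)\prod_{a=1}^mC_{k_a}(\sigma^a).$$

The proof occupies §§4.2–4.6. The symbol $\doteq$ means equality up to a nonzero factor independent of the parameters $\sigma,\epsilon,s$. The word *random* refers to normalized Haar measure.

**4.2. An auxiliary integral.** — Until §4.6, $N$ is fixed and $\lambda$ is any partition with at most $N$ parts, completed by zeros. For $x_1,\dots,x_N\in V_{\mathcal O}$ and an integral hermitian matrix $\Theta$, put
$$\Gamma=\big(\langle(t-X)^{-1}x_a,x_b\rangle\big)+\Theta .$$
By the normal form, $\Gamma=\mathbf x(t)^*\operatorname{diag}(q_it^{-\lambda_i})\,\mathbf x(t)$ plus a polynomial in $t$, where $\mathbf x(t)$ is a polynomial matrix. The Cauchy–Binet formula then gives two facts.

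- (4.2.1) $\bigwedge^j\Gamma=t^{-\lambda_1-\dots-\lambda_j}(\phi_j^\Gamma+O(t))$ for a hermitian form $\phi_j^\Gamma$ on $\bigwedge^jE^N$.
- (4.2.2) Suppose $\lambda_1=\lambda_k>\lambda_{k+1}$, and that $x$ maps $E^N$ onto $\bar V=V/\ker X^{\lambda_1-1}$, with kernel $H$. Then $\phi^\Gamma_j$ factors through $\bigwedge^j\bar V$ for $j\leq k$, and through $\bigwedge^k\bar V\otimes\bigwedge^{j-k}H$ for $j\geq k$.

Let $D_j(\Gamma)=\phi_j^\Gamma(\mathbf e_1\wedge\dots\wedge\mathbf e_j)$, where $(\mathbf e_a)$ is the standard basis. For characters $\chi_j=|\cdot|^{\sigma_j}\eta^{\epsilon_j}$, with arbitrary $\epsilon_j$ and $\chi_{N+1}=1$, put
$$\chi(\Gamma)=\prod_{j\leq N}\chi_j(D_j/D_{j-1}).$$
Let $\omega_\chi(X)$ be the mean of $\chi(\Gamma)$ over random $(x,\Theta)$, and put $\Omega_\lambda(\chi)=\int_{\mathfrak o^\circ}\omega_\chi(X)\,dX$. This converges when $\chi$ is *dominant*, meaning $\operatorname{Re}\sigma_1\geq\dots\geq\operatorname{Re}\sigma_N\geq0$, because $|D_j|\leq1$.

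**Proposition 4.2.1.** — *For dominant $\chi$,*
$$\Omega_\lambda(\chi)\doteq\prod_{i<j}r_{ij}^{\lceil(\lambda_i-\lambda_j)/2\rceil}\prod_{\substack{i<j\\ \lambda_i\equiv\lambda_j\ (2)}}b_{ij}.$$

**4.3. Two known integrals.** — Let $\gamma$ be a random $k\times l$ matrix over $\mathcal O_E$, with $k\leq l$. Take the wedge product of the first $j$ columns of $\binom{\gamma}{1_l}$. Let $\xi_j$ be its component in $\bigwedge^jE^k$ if $j\leq k$, and in $\bigwedge^kE^k\otimes\bigwedge^{j-k}E^l$ if $j\geq k$.

The $\xi_j$ are almost surely Plücker vectors of a flag passing through $E^k$. So
$$\xi_j=c_j\cdot g(\mathbf e_1\wedge\dots\wedge\mathbf e_j)$$
for some $g\in GL_k(\mathcal O_E)\times GL_l(\mathcal O_E)$ that depends only on $\gamma$. Here $\nu_j=|c_j|_E\leq1$ is the norm of the vector of maximal minors of the first $j$ columns of $\gamma$.

**Lemma 4.3.1** (a form of the Gindikin–Karpelevich formula). — *The mean of $\prod_j(\nu_j/\nu_{j-1})^{\sigma_j}$ is $\doteq\prod_{i\leq k<j\leq l+1}r_{ij}$, where $r_{ij}$ is formed with $l$ in place of $N$.*

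**Proof.** — For $k=1$, use induction on $l$ and the independence of the norm and the direction of a random vector.

In general, define $\nu_j'$ like $\nu_j$, but with only the first $\min(j,k)$ rows. Restrict each row to the common kernel of the preceding ones. The case $k=1$ then shows that the mean for $\nu'$ is $\doteq\prod_{i\leq k}\prod_{j>i}r_{ij}$.

Now multiply $\gamma$ on the left by a random element of $GL_k(\mathcal O_E)$. This shows that the mean for $\nu'$ is the mean for $\nu$ times a factor independent of $l$. For $l=k$, the ratios $\nu_j/\nu_{j-1}$ are independent norms of random vectors of rank $k+1-j$. So that factor is $\doteq\prod_{i<j\leq k}r_{ij}$. □

We also use Hironaka's formula for the spherical function at the unit hermitian form [Hi]. If $g\in GL_l(\mathcal O_E)$ is random and $D_j$ are the leading principal minors of $g^*g$, then for dominant $\chi$ the mean of $\prod_j\chi_j(D_j/D_{j-1})$ is
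$$\doteq\prod_{1\leq i<j\leq l}\frac{\zeta(j-i,\ \eta^{j-i+1}\chi_i/\chi_j)}{\zeta(j-i+1,\ \eta^{j-i}\chi_i/\chi_j)}.\tag{4.3.1}$$
At a split place this is the factor met in the last proof, computed over $F$.

Take $\chi_j=1$ for $j>N$ and let $l\to\infty$. The first $N$ columns of $g$ become independent random vectors. Their Gram matrix is then a sum of $l$ independent rank-one matrices, and becomes equidistributed among integral hermitian matrices. The product telescopes, and we obtain Proposition 4.2.1 for $\lambda=0$.

**4.4. Removing an isotropic subspace.** — Let $k$ satisfy one of the following conditions.

- (a) $\lambda_k-\lambda_{k+1}\geq2$. We put $k'=0$ and $W=W_{1^k}(X)$.
- (b) $\lambda_1=\lambda_k=p\geq2$ and $\lambda_{k+1}=p-1$. We let $k'$ be the multiplicity of $p-1$, and put $W=X^{p-1}V$.

The endomorphism $X'$ induced on $W^\perp/W$ lies in the orbit $\mathfrak o'$ whose type $\lambda'$ is the decreasing rearrangement of $\lambda-2\cdot1^k$.

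By the Iwasawa decomposition we may fix $W$ and an integral splitting $V=W\oplus V'\oplus W^*$. Let $(e_a^*)$ be an integral basis of $W^*$. Then $X$ is determined by $X'$, the components $u_a\in V'$ of the $Xe_a^*$, and the matrix $Y=(\langle Xe_a^*,e_b^*\rangle)$.

Put $V''=V'$ in case (a), and $V''=\ker X'^{\,p-2}$ in case (b). In case (b), the inclusion $X^{p-1}V\subset W$ says precisely that $u_a\in V''$. In both cases $(u,Y)$ ranges over a dense open subset of $V''^k\times\operatorname{Herm}_k$.

Give $V''$ the Haar measure normalized by its lattice, and put $\phi_0=1$. We claim that
$$dX\doteq\|\phi_k(X)\|^{k'}\,\|\phi_{k'}(X')\|^{-k}\,dk\,dX'\,du\,dY,\tag{4.4.1}$$
where $dk$ is the measure on $K$.

In case (b), $V'/V''$ carries the nondegenerate form $\langle X'^{\,p-2}\cdot,\cdot\rangle$, whose discriminant on the lattice has absolute value $\|\phi_{k'}(X')\|$. So in both cases $\|\phi_{k'}(X')\|^{-k}du$ comes from an algebraic volume form that is invariant under $U(V')$. An element $g\in GL(W)$ multiplies $du\,dY$ by $|\det g|_E^{\dim V'-k'+k}$, and $\|\phi_k(X)\|$ by $|\det g|_E$. The density in (4.4.1) therefore transforms by the modulus character $|\det g|_E^{\dim V'+k}$ of the stabilizer of $W$. Both sides thus come from invariant volume forms on $\mathfrak o$, which proves the claim.

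Write $x_a=x_a^++x_a'+x_a^-$ in $W\oplus V'\oplus W^*$, and let $\gamma$ be the $k\times N$ matrix of the $x_a^-$. Solving the triangular system for $(t-X)^{-1}x_a$ gives
$$\Gamma=\tilde\gamma^*\,\Gamma'\,\tilde\gamma,\qquad\tilde\gamma=\binom{t^{-1}\gamma}{1_N}.$$
Here $\Gamma'$ is the matrix attached to $X'$, the tuple $(u,x')$, and the constant term $\begin{pmatrix}Y&x^+\\x^{+*}&\Theta\end{pmatrix}$. This constant term is a random integral hermitian matrix.

The wedge product of the first $j$ columns of $\tilde\gamma$ is $t^{-\min(j,k)}(\xi_j+O(t))$. Hence, with the notation of §4.3,
$$D_j(\Gamma)=c_j\bar c_j\,D_j(g^*\Gamma'g).\tag{4.4.2}$$
On the right, $D_j$ denotes the coefficient of $t^{2\min(j,k)-\lambda_1-\dots-\lambda_j}$ in the $j$-th principal minor.

We must check that the term $O(t)$ has no effect. This is clear when that exponent is the extreme one allowed by (4.2.1) for $\lambda'$. The only other case is (b) with $j<k+k'$. There, the entries of $\Gamma'$ that involve some $u_a$ have poles of order at most $p-2$, and the others of order at most $p-1$. The coefficient is then the product of the leading minors of the two diagonal blocks. It is unchanged when $u_a$ is replaced by $u_a+tx'$.

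The law of $\Gamma'$ is independent of $\gamma$ and invariant under $g$, and $\|\phi_k(X)\|=|D_k(\Gamma')|$. Let $\Psi$ be a bounded function of $X'$, invariant under the stabilizer of the lattice. Lemma 4.3.1 gives
$$\int_{\mathfrak o^\circ}\Psi(X')\|\phi_k(X)\|^s\omega_\chi(X)\,dX\doteq C_k(\sigma)\int_{\mathfrak o'^\circ}\Psi(X')\,\|\phi_{k'}(X')\|^{-k}\,\mathbb E\big[|D_k(\Gamma')|^{s+k'}\chi(\Gamma')\big]\,dX'.\tag{4.4.3}$$
In case (a) the mean is $\omega_{\chi'}(X')$, where $\chi'$ has parameters $(\sigma+s1^k,\epsilon)$.

**4.5. Proof of Proposition 4.2.1.** — Suppose $X'$ has $k'\geq1$ blocks of maximal size $p-1$, and let $V''=\ker X'^{\,p-2}$. Call a tuple *adapted* if its first $k'$ vectors lift a random integral basis of $V'/V''$ through a fixed section, and the others are random integral vectors of $V''$. Let $\omega^\flat_\chi(X')$ be the mean of $\chi(\Gamma)$ over adapted tuples and random constant terms.

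A random $l$-tuple is obtained from an adapted $(k'+l)$-tuple by the substitution $\binom{\gamma}{1_l}$, with $\gamma$ random and independent. This substitution also takes a random constant term to a random one. By (4.2.2), only $\xi_j$ contributes to $D_j$. So Lemma 4.3.1 gives
$$\omega_\chi(X')\doteq C_{k'}(\sigma)\,\omega^\flat_\chi(X').\tag{4.5.1}$$

We now argue by induction on $|\lambda|$. If $\lambda_1=1$, apply (4.5.1) to $X'=0$, for which $V''=0$. The mean $\omega^\flat_\chi$ is then the product of (4.3.1) and of the integral for $\lambda=0$ in the remaining variables. This is the stated formula.

If $\lambda_1\geq2$, let $k$ be the multiplicity of $\lambda_1$. In case (a), (4.4.3) reads $\Omega_\lambda\doteq C_k\,\Omega_{\lambda'}$, which concludes.

In case (b), divide $\{1,\dots,N+1\}$ into consecutive intervals $I,I',J$, with $|I|=k$ and $|I'|=k'$. Write $r(I,J)$ for the product of $r_{ij}$ over $I\times J$. We use this notation for any ordered pair of intervals, keeping $\sigma_{ij}=j-i+\sigma_i-\sigma_j$.

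In (4.4.3), apply the above substitution to the vectors $x'$ that follow $u$. This produces the factor $r(I',J)$ and leaves the tuple $u$ followed by an adapted tuple. Move the $k'$ lifts in front of $u$. The resulting tuple is adapted. By the block structure noted in §4.4, the ratios $D_j/D_{j-1}$ are permuted in the same way. Absorbing the two powers in (4.4.3) into the characters, we get
$$\Omega_\lambda(\chi)\doteq r(I,I')\,r(I,J)\,r(I',J)\int_{\mathfrak o'^\circ}\omega^\flat_{\chi'}(X')\,dX',$$
$$\chi'=\big((\chi_i|\cdot|^{-k})_{i\in I'},\ (\chi_i|\cdot|^{k'})_{i\in I},\ (\chi_i)_{i\in J}\big).$$
The passage from $\chi$ to $\chi'$ simply permutes the pairs $(\sigma_i-i,\epsilon_i)$.

For dominant $\chi'$, (4.5.1) shows that the last integral is
$$\doteq\Omega_{\lambda'}(\chi')\big/\big(r(I',I)\,r(I',J)\big).$$
By Tonelli's theorem that integral converges absolutely both for dominant $\chi$ and for dominant $\chi'$. Its domain of absolute convergence is a convex tube, so the expression just found persists by analytic continuation. Thus $\Omega_\lambda(\chi)$ is, up to a constant, the product of the proposition for $(\lambda',\chi')$ multiplied by
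$$r(I,I')\,r(I,J)/r(I',I).$$
The order within each parity class of parts is unchanged, and so are the $b_{ij}$. This gives the product for $(\lambda,\chi)$. □

**4.6. Proof of Theorem 4.1.1.** — Now $N$ is the number of parts of $\lambda$. If $\lambda_k>\lambda_{k+1}$, then $D_k\equiv q_1\cdots q_k$ modulo norms. So $\omega_\chi=\kappa_\epsilon$ when $\sigma=0$ and $\epsilon\in\mathcal E$.

Apply case (a) of (4.4.3) with $k=k_1,\dots,k_m$ in turn. The integral of the theorem becomes
$$c_\lambda\prod_{a=1}^mC_{k_a}(\sigma^{a-1})\cdot\Pi_{\lambda^0}(\sigma^m,\epsilon),$$
where $\Pi_\lambda$ denotes the product in Proposition 4.2.1. Taking $s=0$ shows that $c_\lambda$ is the constant such that $\Omega_\lambda=c_\lambda\Pi_\lambda$.

Let all the differences $\sigma_j-\sigma_{j+1}$ tend to $+\infty$. We find that $c_\lambda$ is the measure of the set where all the $D_j$ are units. This condition forces $X\in\mathfrak o(\mathcal O)$, a set of measure $\Delta$.

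Fix such an $X$, and let $d=\#\{j\geq i:\lambda_j=\lambda_i\}$. The conditional probability that $D_i/D_{i-1}$ is a unit is the proportion of anisotropic vectors in a residual hermitian space of dimension $d$. This proportion is $\zeta(1,1)^{-1}\zeta(d,\eta^d)^{-1}$. By telescoping, its inverse is the value at $\sigma=\epsilon=0$ of
$$\prod_{j:\ \lambda_j<\lambda_i}r_{ij}\prod_{j>i:\ \lambda_j=\lambda_i}b_{ij}.$$

The factors $b_{ij}$ with $\lambda_i=\lambda_j$ therefore cancel those in $\Pi_{\lambda^0}(\sigma^m,\epsilon)$. Moreover $\sigma^a_i-\sigma^a_j$ changes only at the steps with $i\leq k_a<j$, whence
$$\prod_aC_{k_a}(\sigma^{a-1})=\prod_aC_{k_a}(\sigma^a)\prod_{\lambda_i>\lambda_j}\frac{r_{ij}(0)}{r_{ij}(\sigma^m)} .$$
The theorem follows. □

**4.7. The heights are almost additive.** — After cancellation, the factors in Theorem 4.1.1 whose argument is $1$ at $s=0$ all lie in the numerator. There is one for each letter of the word. If the $a$-th letter is the $b$-th occurrence of $k$, this factor is
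$$\zeta_E(1+\sigma_k^a-\sigma^a_{k+1}),\tag{4.7.1}$$
unless $2b=\lambda_k-\lambda_{k+1}$, in which case $\zeta_E$ is replaced by $\zeta(\cdot,\eta^{\epsilon_k+\epsilon_{k+1}})$. All other arguments are at least $2$ at $s=0$.

Both sides of the theorem are power series in the $q^{-s_a}$, with nonnegative coefficients for $\epsilon=0$. So the theorem also holds for $\operatorname{Re}s_a>-c$, and $\int_{\mathfrak o^\circ}e^{c\sum h_\mu}dX$ is bounded uniformly in $v$.

**Lemma 4.7.1.** — *Let $\mathcal B\subset\mathfrak o^\circ$ be the set where $h_\mu\neq\sum_kh_{\mu[k]1^k}$ for some $\mu$. For small $c>0$, uniformly in $v$,*
$$\int_{\mathcal B}e^{c\sum_\mu h_\mu}\,dX=O(q^{-3/2}).$$

**Proof.** — On $\mathcal B$, one of the quantities
$$\partial=(h_{\mu+1^k}-h_\mu)-(h_{\mu+1^k+1^{k'}}-h_{\mu+1^{k'}}),\qquad k\neq k',$$
is nonzero. By (4.4.2), case (a), removing $W_{1^{k'}}$ cannot decrease $\|\phi_k\|$. Hence $\partial\in\mathbb N\log q$.

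The two terms of $\partial$ are the increments $R_a$ attached to the same occurrence of $k$ in two different words. Their integrals are obtained by differentiating Theorem 4.1.1 at $s=0$, $\epsilon=0$. The factors (4.7.1) contribute equally to both. So $\int\partial\,dX=O(q^{-2}\log q)$, and $\mathcal B$ has measure $O(q^{-2})$. Hölder's inequality concludes. □

## 5. Asymptotics of truncated orbital integrals

**5.1. Statement.** — Let $f=f_S\otimes\mathbf 1^S$, where $\mathbf 1^S$ is the characteristic function of the integral points outside $S$.

**Theorem 5.1.1.** — *We have*
$$J_{\mathfrak o}(f)=\frac{\Delta^S}{|W(M)|}\sum_{\epsilon\in\mathcal E}\lim_{\Lambda\to0}\sum_{P\in\mathcal P(M)}\frac{\varphi_{P,\epsilon}(\Lambda)\,\psi_{P,\epsilon}(\Lambda)}{\theta_P(\Lambda)} .$$

The proof occupies the rest of this section. By linearity we may assume $f\geq0$. Put $\mathcal J^*=\mathcal J\setminus\{0\}$, and let $\mathbf m$ be the image of the positive measure $f\sum_\epsilon\kappa_\epsilon\,dX$ under the map $h=(h_\mu):\mathfrak o(\mathbb A)\to\mathbb R^{\mathcal J^*}$. Put
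$$I(\mathbf t)=\mathbf m\{h:\ h_\mu\leq t_\mu\text{ for all }\mu\},\qquad\mathbf T=(T_{|\mu|})_{\mu\in\mathcal J^*}.$$

**5.2. Change of truncation.**

**Proposition 5.2.1.** — *For $T$ large, $I(\mathbf T)=J^T_{\mathfrak o}(f)+O(e^{-c\|T\|})$.*

**Proof.** — If $F^G(g,T)=1$, then $h(g^{-1}Xg)\leq\mathbf T$ for all $X\in\mathfrak o(F)$, by (3.3.1). In view of Lemma 3.1.1 and (2.3.1), we must bound the contribution of the pairs $(g,X)$ with $F^G(g,T)=0$ and $h(g^{-1}Xg)\leq\mathbf T$.

Take $g$ in a Siegel set, with split component $a$, and put $H=H_0(g)$. Some $\varpi_d(H-T)$ is positive. Langlands's combinatorial lemma gives a proper standard parabolic subgroup $Q$ such that $(H-T)_Q$ lies in the open positive chamber and $(H-T)^Q$ in the closed negative obtuse cone. For every simple root $\alpha$ outside the Levi factor of $Q$, we then have
$$\varpi_\alpha(H-T)>0,\qquad\alpha(H)\geq\alpha(T)+\alpha((H-T)_Q).$$
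Since $H$ is dominant up to a bounded vector, $\|H^Q\|\ll\|T\|$. We can therefore choose such an $\alpha$ with
$$\alpha(H)\geq c(\|H\|+\|T\|).$$
Let $P_\alpha$ be the corresponding maximal parabolic subgroup, and $U_d$ the subspace it stabilizes.

If $f(g^{-1}Xg)\neq0$, then $a^{-1}Xa$ lies in a fixed compact set. As $\alpha(H)$ is large, $X=Y+Y'$ with $Y\in\mathfrak m_\alpha(F)$ and $Y'\in\mathfrak n_\alpha(F)$.

Since $\varpi_d(H)>T_d$, the subspace $U_d$ is not one of the $W_\mu(X)$. By Lemma 3.2.1, $Y+Y'$ is not in the orbit induced from $Y$. This is a rank condition on $\operatorname{ad}X$, which confines $Y'$ to a hypersurface of degree bounded independently of $Y$.

In rational coordinates, $Y'$ ranges over the lattice points of a box whose sides are all $\gg e^{c\alpha(H)}$. The proportion of these points on the hypersurface is $O(e^{-c\alpha(H)})$. The number of possible $X$ is thus $\ll\delta_{P_0}(a)e^{-c\alpha(H)}$. The Haar measure has density $\delta_{P_0}(a)^{-1}$, so the total contribution is
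$$\ll\int e^{-c(\|H\|+\|T\|)}\,dH\ll e^{-c\|T\|}.\qquad\square$$

If $m=0$, the theorem now follows from Theorem 4.1.1. We assume $m\geq1$.

**5.3. The Laplace transform.** — For $z\in\mathbb C^{\mathcal J^*}$ put
$$Z(z)=\int e^{-\langle z,h\rangle}\,d\mathbf m,\qquad\ell_{k,b}(z)=\sum_\mu z_\mu\min(b,\mu[k])\quad(1\leq b\leq m_k).$$
By Theorem 4.1.1, the integral converges when all $\operatorname{Re}z_\mu\geq0$ and the inequality is strict for the largest $\mu$.

For $P\in\mathcal P(M)$, let $z_P(\Lambda)$ have coordinate $s_a-s_{a+1}$ at $\mu^a$ and $0$ elsewhere. Then $\langle z_P(\Lambda),h\rangle=\langle\Lambda,R_P\rangle$. Also, the $\ell_{k,b}(z_P(\Lambda))$ are the linear factors in (1.3.1).

**Proposition 5.3.1.** — *The function $\tilde Z(z)=Z(z)\prod_{k,b}\ell_{k,b}(z)$ extends holomorphically, with polynomial growth, to a tube $\|\operatorname{Re}z\|<c$. Moreover*
$$\tilde Z(z_P(\Lambda))=\Delta^S\sum_\epsilon\varphi_{P,\epsilon}(\Lambda)\,\psi_{P,\epsilon}(\Lambda).$$

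**Proof.** — The function $Z$ is a sum over $\epsilon$ of Euler products. The factor at $S$ is holomorphic and bounded in the tube, by (3.3.2).

Fix a word. If its $a$-th letter is the $b$-th occurrence of $k$, put $s_a(z)=\sum_{\mu[k]\geq b}z_\mu$. Outside the set $\mathcal B$ of Lemma 4.7.1 we have $\langle z,h\rangle=\sum_as_a(z)R_a$. So the local factor at $v\notin S$ is that of Theorem 4.1.1 at $s(z)$, multiplied by $1+O(q_v^{-3/2})$ uniformly in the tube. The product of these corrections is holomorphic and bounded.

The L-functions (4.7.1) have arguments $1+\ell_{k,b}(z)$, so the factors $\ell_{k,b}$ remove their poles. They have polynomial growth in vertical strips. All the other L-functions lie in their region of absolute convergence. This proves the first assertion.

For the second, apply Theorem 4.1.1 to the word of $P$, with $\Lambda$ in the positive chamber of $P$, and continue analytically. □

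**5.4. End of the proof.** — Identify $\mathfrak a_M$ with $\mathbb R^m$, with coordinates $p_{k,b}$. The cone
$$\mathcal C=\{p:\ p_{k,1}\geq\dots\geq p_{k,m_k}\geq0\text{ for all }k\}$$
is a fundamental domain for $W(M)$. Let $\mathbf l$ be the image of Lebesgue measure on $\mathcal C$ under
$$p\mapsto\Big(\sum_k\sum_{b\leq\mu[k]}p_{k,b}\Big)_{\mu\in\mathcal J^*}.$$
Its Laplace transform is $\prod\ell_{k,b}^{-1}$.

For a set $A$ of blocks of $M$, let $\mu(A)$ be the sum of the corresponding $1^k$. Then $\mathbf l\{h\leq\mathbf t\}$ is $|W(M)|^{-1}$ times the volume of the polytope
$$\Big\{p\in\mathbb R^m:\ \sum_{a\in A}|p_a|\leq t_{\mu(A)}\text{ for all }A\neq\emptyset\Big\}.$$
Recall that $d\mapsto T_d$ is strictly increasing and strictly concave. So for $\|\mathbf t-\mathbf T\|\leq c\|T\|$, this polytope is the convex hull of a positive orthogonal family. By [A1, §6], its volume is the polynomial
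$$\operatorname{Vol}(\mathbf t)=\lim_{\Lambda\to0}\sum_Pe^{\langle z_P(\Lambda),\mathbf t\rangle}\,\theta_P(\Lambda)^{-1}.$$

Let $\beta_\delta$, for $0<\delta<1$, be the rescalings of a smooth probability density, supported in the cubes $[-\delta,\delta]^{\mathcal J^*}$. Proposition 5.3.1 and Fourier inversion show that $\tilde Z\hat\beta_\delta$ is the Laplace transform of a function $\nu_\delta$ with
$$|\nu_\delta(y)|\ll\delta^{-A}e^{-c\|y\|}$$
for some fixed $A$. Comparing Laplace transforms gives $\mathbf m*\beta_\delta=\nu_\delta*\mathbf l$. Hence, for $\mathbf t$ at bounded distance from $\mathbf T$,
$$(I*\beta_\delta)(\mathbf t)=\frac1{|W(M)|}\int\nu_\delta(y)\operatorname{Vol}(\mathbf t-y)\,dy+O(\delta^{-A}e^{-c\|T\|}).$$
The main term is $(\mathsf p*\beta_\delta)(\mathbf t)$, where $\mathsf p$ is the polynomial
$$\mathsf p(\mathbf t)=\frac1{|W(M)|}\lim_{\Lambda\to0}\sum_P\tilde Z(z_P(\Lambda))\,e^{\langle z_P(\Lambda),\mathbf t\rangle}\,\theta_P(\Lambda)^{-1}.$$

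Since $\mathbf m$ is positive, $I$ increases in each coordinate. So $I(\mathbf T)$ lies between the values of $I*\beta_\delta$ at $\mathbf T\pm(\delta,\dots,\delta)$. This gives
$$I(\mathbf T)=\mathsf p(\mathbf T)+O(\delta\|T\|^m+\delta^{-A}e^{-c\|T\|}).$$
Take $\delta=e^{-c\|T\|/(2A)}$. By Proposition 5.2.1, the polynomials $J^T_{\mathfrak o}(f)$ and $\mathsf p(\mathbf T)$ have a difference tending to $0$ in an open cone. They are therefore equal. Setting $T=0$ proves Theorem 5.1.1. □

## 6. Computation of Arthur's global coefficients

**6.1. The expansion.** — A Levi subgroup $L\in\mathcal L(M)$ gathers some blocks of $M$ into general linear factors and puts the others in its unitary factor. Let $\mu_L$ be the sum of the $1^k$ over the former blocks. Let $\mathfrak o_L$ be the orbit of $L$ induced from that of $M$. Its unitary component has type $\lambda^L=\lambda-2\mu_L$.

An $L(F_S)$-orbit $u$ in $\mathfrak o_L(F_S)$ is determined by its unitary component. Let $u^G$ be the set of $X\in\mathfrak o(F_S)$ such that $X_{\mu_L}$ is isomorphic to that component, and put
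$$J_L(u,f_S)=\int_{u^G}f_S(X)\,v_L(X)\,d_SX .$$
Let $\mathcal E_L\subset\mathcal E$ consist of the $\epsilon$ with $\epsilon_i=\epsilon_j$ whenever $\lambda^L_i=\lambda^L_j$. By §3.2, for such $\epsilon$ the function $\kappa_\epsilon$ is constant on $u^G$. Call its value $\kappa_\epsilon(u)$. Let $W^L(M)$ be the Weyl group of $M$ in $L$.

**Theorem 6.1.1.** — *We have*
$$J_{\mathfrak o}(f_S\otimes\mathbf 1^S)=\sum_{L\in\mathcal L(M)}\frac{|W^L(M)|}{|W(M)|}\sum_ua^L(S,u)\,J_L(u,f_S),\tag{6.1.1}$$
$$a^L(S,u)=\frac{\Delta^S}{|W^L(M)|}\sum_{\epsilon\in\mathcal E_L}\kappa_\epsilon(u)\,(\varphi_\epsilon)_M^L .$$
*For $S$ large enough, the $J_L(u,\cdot)$ are Arthur's weighted orbital integrals, normalized as in §6.3, and the $a^L(S,u)$ are the coefficients of his expansion.*

Theorem 1.3.1 is the case $L=G$.

**6.2. Proof of (6.1.1).** — Put $\tilde C_k(\sigma)=(\sigma_k-\sigma_{k+1})C_k^S(\sigma)$. Inspection of each pair $(i,j)$ shows that
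$$\tilde C_k(\sigma+s1^k)\,\tilde C_{k'}(\sigma+s1^k+s1^{k'})$$
is symmetric in $k$ and $k'$. Hence $(\varphi_{P,\epsilon})_P$ is a $(G,M)$-family.

Let $Q\in\mathcal P(L)$. For $P\subset Q$, group the factors of (1.3.1) according to the factors of $L$, putting $B_\epsilon^S$ with the unitary one. Each group depends on $P$ only through the intersection of $P$ with that factor of $L$. It involves the variables of earlier factors only through the sum of their $s_a1^{k_a}$, which does not depend on $P\subset Q$.

So $\sum_{P\subset Q}\varphi_{P,\epsilon}/\theta_P^Q$ is a product of holomorphic functions, one for each factor of $L$. The value at $0$ of each can be computed after setting the earlier variables to $0$. Therefore $(\varphi_\epsilon)_M^Q$ depends only on $L$.

If $\epsilon\notin\mathcal E_L$, there is a $k$ with $\lambda^L_k=\lambda^L_{k+1}$ and $\epsilon_k\neq\epsilon_{k+1}$. Then $B^S_\epsilon$ contains the factor $b_{k,k+1}/r_{k,k+1}$, which vanishes when $\sigma_k=\sigma_{k+1}$. No block of size $k$ lies in the unitary factor of $L$. So $(\varphi_\epsilon)_M^L=0$.

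Now apply (2.3.2) to Theorem 5.1.1, using
$$(\psi_\epsilon)_L=\int_{\mathfrak o(F_S)}f_S\,\kappa_\epsilon\,v_L\,d_SX .\qquad\square$$

**6.3. Comparison with Arthur's weights.** — We recall the construction of [A4, §§3–5]. Fix $Q_1\in\mathcal P(L)$. Let $\pi=\exp(\tau X)$ with $X\in\mathfrak o_L+\mathfrak n_{Q_1}$, and let $\pi_L$ be its component in $L$. For regular $a\in A_L$, write $a\pi=\nu^{-1}a\pi_L\nu$ with $\nu\in N_{Q_1}$.

Let $U$ belong to the flag of some $Q\in\mathcal P(L)$, with standard Plücker vector $w$. Arthur multiplies a tensor power of $\nu^{-1}(w\otimes\bar w)$ by a monomial in the $a^\beta-a^{-\beta}$. The result extends to a regular function of $(a,\pi)$, whose value $\mathcal W_U(\pi)$ at $a=1$ is not identically zero. The norms of the $\mathcal W_U$ define a $(G,L)$-family. Its weight is integrated over $K_S$ and $u\,N_{Q_1}(F_S)$.

We form the monomials, at every place, with the reduced roots $\beta$ of the $F$-split torus $A_L$. Another convention multiplies the $(G,L)$-family by one independent of $\pi$, and (2.3.2) converts one expansion into the other. We scale the invariant measure on $u$ so that the induced measure on $u^G$ is $d_SX$.

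Let $\mu\in\mathcal J$ be the sum of the $1^k$ over the blocks of $U$. The morphism $\mathcal W_U$ is equivariant under $Q_1$, up to a character. So it vanishes nowhere on the open $Q_1$-orbit, where $X\in\mathfrak o$.

There it is attached to a limit $U'$ of the subspaces $\nu^{-1}U$. This limit is isotropic and $X$-stable. By semicontinuity, the types of $X$ on $U'$ and on $U'^\perp/U'$ are dominated by $\mu$ and $\lambda-2\mu$. Lemma 3.2.1 forces equality and gives $U'=W_\mu(X)$.

Thus $\mathcal W_U$ is a power of $\Phi_\mu$ times an eigenfunction of $Q_1$ on its open orbit. Such a function is determined by its character, up to a constant in $F^\times$. The $\Phi_{\mu'}$ attached to the flag of $Q_1$ provide eigenfunctions for a basis of the characters. Comparing characters, we find that Arthur's family is
$$e^{-\langle\Lambda,\,R_Q(X)-R_{Q_1}(X)\rangle},$$
up to powers of the $S$-absolute values of finitely many elements of $F^\times$. These absolute values equal $1$ for $S$ large. A common translation does not change the weight, so Arthur's weight is $v_L$.

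**6.4. Uniqueness of the coefficients.** — Since induction adds partitions, the pairs of a Levi subgroup and an orbit that induce $\mathfrak o$ are, up to conjugacy, the $(L,\mathfrak o_L)$ with $L\in\mathcal L(M)/W(M)$. Grouping conjugate terms, as in [C1, §6.3], puts the part of Arthur's expansion [A2, §8] belonging to $\mathfrak o$ in the form (6.1.1). The following lemma shows that the coefficients agree, and completes the proof of Theorem 6.1.1.

**Lemma 6.4.1.** — *If $|S|\geq|\mathcal J|$, the functions $v_L$, for $L\in\mathcal L(M)/W(M)$, are linearly independent on each $G(F_S)$-orbit of $\mathfrak o(F_S)$.*

**Proof.** — The weight $v_L$ is a homogeneous polynomial of degree $d=\dim\mathfrak a_L$ in the $h_\mu$. Each $Q\in\mathcal P(L)$ gives a chain of $d$ elements of $\mathcal J^*$, and this chain determines $L$ up to $W(M)$. The product of the $h_\mu$ over a chain of length $d$ has coefficient in $v_L$ equal to $(-1)^d$ times the number of $Q$ giving that chain. So these polynomials are linearly independent.

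It remains to show that no nonzero polynomial vanishes on the values of $h$ along an orbit. To each $\mu'\in\mathcal J$ other than the largest, assign its own place $v\in S$. Choose a generic isotropic vector $e\in W_{\mu'}(X_v)^\perp$. Conjugate $X_v$ by the element that acts by $x^{-1}$ on $e$, by $x\in F_v^\times$ on a dual isotropic vector, and trivially on their orthogonal.

As $|x|\to\infty$, the height $h_\mu$ changes by $-\log|x|_E+O(1)$ if $W_\mu\not\subset W_{\mu'}$, and by $O(1)$ otherwise. By Möbius inversion, the indicator functions of the sets $\{\mu:W_\mu\not\subset W_{\mu'}\}$ form a basis of $\mathbb R^{\mathcal J^*}$. So the values of $h$ come within bounded distance of every point of an open cone. A polynomial vanishing on them has zero leading form, and is therefore zero. □
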